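# On the Sign of a Sum over Directed Paths with Random Signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the sum $Z_n$, over all directed paths from $0$ to $(n,\dots,n)$ in $\mathbf Z^d$, of the product of independent random signs along the path. Each sign is negative with probability $p$. In 1985, Nguyen, Spivak, and Shklovskii predicted that the sign of $Z_n$ remains biased as $n\to\infty$ when $p$ is small. The existence of this "sign-ordered phase" in dimensions two and three has been disputed ever since.

We prove that there is no such phase in either dimension: for every $p\in(0,1)$, the probability that $Z_n$ is positive tends to $1/2$ along a set of integers of density one. The proof shows that $Z_n$ is carried by a bounded number of sites on each level, and that the signs around those sites can be reversed with almost no change in the law of the environment.

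## 1. Introduction and Statements of Main Results

Let $\{\eta_x\}_{x\in\mathbf Z^d}$ be independent random variables with
$$\mathrm P\{\eta_x=-1\}=p,\qquad \mathrm P\{\eta_x=1\}=1-p.$$
A path is *directed* if its steps belong to $\{e_1,\dots,e_d\}$. With $\mathbf 1:=(1,\dots,1)$, define
$$Z_n:=\sum_{\pi:\,0\to n\mathbf 1}\ \prod_{x\in\pi\setminus\{0,n\mathbf 1\}}\eta_x ,\tag{1.1}$$
where the sum is over directed paths. Nguyen, Spivak, and Shklovskii [NSS] introduced such sums as models of tunneling amplitudes in a disordered insulator. Their order parameter is
$$\Delta_n:=\mathrm P\{Z_n>0\}-\mathrm P\{Z_n<0\}.$$

**Definition 1.1.** The model is *sign ordered* if $\liminf_{n\to\infty}|\Delta_n|>0$.

They predicted a *sign phase transition*, with sign order below a critical concentration $p_c>0$. Our main result is that $p_c=0$ in both physical dimensions.

**Theorem 1.2.** *Let $d\in\{2,3\}$ and $p\in(0,1)$. Then $\mathrm P\{Z_n=0\}\to0$, and*
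$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N|\Delta_n|=0.\tag{1.2}$$
*In particular, the model is not sign ordered, and $\mathrm P\{Z_n>0\}\to1/2$ along a set of density one.*

**Remark 1.3.** The restriction on $d$ is sharp, by the standard second-moment argument [IS, Bol]. We have $\mathrm E(Z_n^2)/(\mathrm EZ_n)^2=\mathrm E(1-2p)^{-2V}$, where $V$ counts the common interior sites of two independent uniform paths from $0$ to $n\mathbf 1$. If $d\ge4$, the local limit theorem gives $\mathrm E\binom Vk\le C^{k+1}$, uniformly in $n$. The ratio therefore tends to one as $p\downarrow0$, uniformly in $n$, and Chebyshev's inequality yields sign order. ∎

**Remark 1.4.** By (1.2), the only possible limit of $\Delta_n$ is zero. We do not prove convergence along the full sequence. ∎

Let us describe the history of the problem. Shapir and Wang [SW] objected early on that intersections of paths should destroy the transition when $d\le3$; see Kardar [Kar] for an account. Numerical studies reached conflicting conclusions [MK, SFZ, IoS]. Kim and Huse [KH] argued that sign order is unstable whenever the paths are pinned by the disorder.

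Baldwin, Laumann, and Spivak [BLS] gave a rare-event argument against sign order when $d=2$. For $d=3$ they reported strong numerical evidence in its favor, using a different step set and flat initial data. They listed three possible scenarios for $d=3$ and asked which one holds. For the model (1.1), Theorem 1.2 establishes the third, namely that sign order is ultimately unstable.

All of these arguments are heuristic or numerical. Derrida, Evans, and Speer [DES] treated complex weights rigorously on trees. We know of no earlier theorem on the sign of (1.1) when $d\in\{2,3\}$ and $p$ is small.

Our proof has two preparatory results. Define the *Liapounov exponents*
$$\gamma(s):=\lim_{n\to\infty}\frac1{dn}\log\mathrm E|Z_n|^s\quad(s>0),\qquad g:=\inf_{s>0}\frac{\gamma(s)}s .$$

**Proposition 1.5.** *If $d\in\{2,3\}$ and $p\in(0,1/2)$, then $\gamma(s)>sg$ for all $s>0$.*

Let $H_k:=\{x:x_1+\dots+x_d=k\}$ be the $k$th *level*, and let $\mu(x)$ be the part of the sum (1.1) that comes from paths through $x$. Throughout, $\theta:=1/4$. For $1\le b<n$, define
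$$\mathcal G_{n,b}(K):=\Big\{Z_n\ne0,\quad \sum_{x\in H_{d(n-b)}}|\mu(x)|^\theta\le K|Z_n|^\theta\Big\}.$$

**Theorem 1.6 (Localization).** *Let $d\in\{2,3\}$ and $p\in(0,1/2)$. For every $\epsilon>0$ there exists $K$ such that*
$$\limsup_{N\to\infty}\frac1N\sum_{b<n\le N}\mathrm P\big(\mathcal G_{n,b}(K)^c\big)<\epsilon\qquad\text{for all }b\ge1.$$

It is essential that $K$ does not depend on $b$.

For positive weights, the gap between the quenched and annealed free energies in these dimensions is due to Comets and Vargas [CV] and Lacoin [Lac]. The idea of deducing localization from such a gap appears in [CH, CSY, Var]. Those proofs rely on positivity, whereas our sums can cancel exactly.

Section 2 controls these cancellations. Proposition 1.5 is proved in Section 3, Theorem 1.6 in Section 4, and Theorem 1.2 in Section 5.

We close with some conventions. From now on $d\in\{2,3\}$. Replacing $\eta$ by $-\eta$, we may assume that $p\le1/2$. If $p=1/2$, reversing the signs on $H_1$ shows that $\Delta_n=0$. Thus we assume after Section 2 that
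$$m:=\mathrm E\eta_0=1-2p\in(0,1).$$
We write $|x|:=x_1+\dots+x_d$, and $\|x\|$ for the Euclidean distance from $x$ to the line $\mathbf R\mathbf 1$. This seminorm induces the Euclidean distance on each level. Constants $c,C$ may change from line to line.

## 2. Cancellations

### 2.1. Path sums

Define
$$T(x,y):=\sum_{\pi:\,x\to y}\ \prod_{z\in\pi\setminus\{y\}}\eta_z ,$$
so that $T(x,x)=1$ and $Z_n=\eta_0T(0,n\mathbf 1)$. The number $T(x,y)$ is an integer with the same parity as the number of paths. Also $|T(x,y)|\le d^{|y-x|}$ and $|T(x,x+ke_i)|=1$. If $x\neq y$, then $\eta_xT(x,y)$ involves only interior sites of paths from $x$ to $y$.

For a finitely supported function $u$ on a level, put $uT(y):=\sum_xu(x)T(x,y)$.

For all real $A$ and $B$, at least one of $|B+A|$ and $|B-A|$ is at least $|A|$. Consequently, if $x$ is on or above the level of $u$ and $y\ne x$, then
$$\mathrm P\big\{|uT(y)|\ge|uT(x)\,T(x,y)|\ \big|\ \eta_z,\ z\ne x\big\}\ge p.\tag{2.1}$$
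We also need a version of (2.1) whose right-hand side is close to one.

**Lemma 2.1.** *Let $u$ be a function on $H_k$, $x\in H_k$, $1\le i\le d$, and $l\ge1$. With probability at least $1-(1-p)^l$, there exists $y\in H_{k+1}$ such that*
$$|uT(y)|\ge(2d)^{-l}|u(x)|,\qquad 0<y_i-x_i\le l,\qquad -l\le y_j-x_j\le0\quad(j\ne i).$$

*Proof.* Put $x^0:=x$. Given $x^t$, put $y^t:=x^t+e_i$. If one of the sites $y^t-e_j$, $j\ne i$, has $|u|\ge|u(x^t)|/(2d)$, call it $x^{t+1}$. Otherwise stop.

If we stop at some $t<l$, then surely $|uT(y^t)|\ge|u(x^t)|/2$. If not, examine $y^{l-1},\dots,y^0$ in that order. Since $x^t_i=x_i+t$, the sign $\eta_{x^t}$ does not enter $uT(y^{t'})$ for $t'>t$. By (2.1), each examination yields $|uT(y^t)|\ge|u(x^t)|$ with conditional probability at least $p$. ∎

**Lemma 2.2.** *For all $M\ge1$ and $\epsilon>0$ there exist $t\in d\mathbf N$ and $R,c>0$ with the following property. If $u$ is a function on $H_k$ and $x\in H_k$, then with probability at least $1-\epsilon$ there are $M$ sites $y\in H_{k+t}$, with distinct first coordinates, such that $\|y-x\|\le R$ and $|uT(y)|\ge c|u(x)|$.*

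*Proof.* Let $Q:=d(l+2)$ and $t:=Q^M$. A leading particle starts at $x$ and moves up one level at a time by Lemma 2.1 with $i=1$. At time $t-Q^j$, for $j=M,\dots,1$, it releases a particle which then moves by Lemma 2.1 with $i=2$. All moves succeed with probability at least $1-(M+1)t(1-p)^l$. This exceeds $1-\epsilon$ for large $l$.

Let $a_j$ be the leader's first coordinate at time $t-Q^j$. The final first coordinate of particle $j$ lies in $[a_j-lQ^j,a_j]$. These intervals are disjoint, because $a_j-a_{j+1}\ge Q^{j+1}-Q^j>lQ^j$. ∎

### 2.2. A small-ball estimate

We use the following consequence of Meka, Nguyen, and Vu [MNV, Theorem 1.7]. Suppose that a multilinear polynomial $Y$ of degree three in the $\eta_x$ has $M$ cubic monomials, in disjoint sets of variables, whose coefficients have modulus at least $a$. Then $\mathrm P\{|Y|<a\}\le\epsilon_p(M)$, where $\epsilon_p(M)\to0$ as $M\to\infty$.

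**Proposition 2.3.** *For all $\epsilon>0$ and $K\ge0$ there exist $h\ge1$ and $c>0$ with the following property. Let $u$ be a function on $H_k$, and let $x\in H_k$, $y\in H_{k+dh}$, $\|x-y\|\le K$, and $|z|>|y|$. Then, conditionally on the signs above $H_{k+dh}$,*
$$\mathrm P\{|uT(z)|\ge c\,|u(x)T(y,z)|\}\ge1-\epsilon.$$

*Proof.* Choose $M$ with $\epsilon_p(M)\le\epsilon/3$. Let $t,R,c$ be given by Lemma 2.2 for $M$ and $\epsilon/3$. Take $\ell=4^j-1$ with $j$ large, and define the integer $h$ by $dh=2t+2\ell$.

The function $v(y'):=\eta_{y'}T(y',z)$ satisfies $v(y')=\sum_i\eta_{y'+e_i}v(y'+e_i)$ below $H_{k+dh}$. This is the recursion for $uT$ on the reflected lattice. So Lemma 2.2 applies at both ends. With probability at least $1-2\epsilon/3$, it produces sites $x^1,\dots,x^M\in H_{k+t}$ and $y^1,\dots,y^M\in H_{k+t+2\ell}$ such that
$$|uT(x^r)|\ge c|u(x)|,\qquad |v(y^r)|\ge c|v(y)|,\qquad\|y^r-x^r\|\le K+2R.$$
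Each family has distinct first coordinates. Define $q^r\in H_{k+t+\ell}$ by
$$q^r:=\begin{cases}x^r+\big(\tfrac{\ell-1}2,\tfrac{\ell+1}2\big)&\text{if }d=2,\\[2pt] x^r+\big(y^r_1-x^r_1,\ \ell-y^r_1+x^r_1,\ 0\big)&\text{if }d=3.\end{cases}$$
These sites are distinct. For large $\ell$, the vectors $q^r-x^r$ and $y^r-q^r$ are nonnegative and have at most two nonzero coordinates. Every binomial coefficient $\binom\ell i$ is odd. Hence $|T(x^r,q^r)T(q^r,y^r)|\ge1$.

Now condition on all signs off the levels $H_{k+t}$, $H_{k+t+\ell}$, and $H_{k+t+2\ell}$. This determines the sites just constructed, and $uT(z)$ becomes a trilinear form in the remaining signs. The coefficient of $\eta_{x^r}\eta_{q^r}\eta_{y^r}$ has modulus at least $c^2|u(x)v(y)|$. The quoted inequality finishes the proof. ∎

**Corollary 2.4.** $\mathrm P\{Z_n=0\}\to0$ *as* $n\to\infty$.

*Proof.* Take $K=0$ in Proposition 2.3, and write $n=k+(d-1)h$ with $k\geq1$. Put $x^1:=ke_1$ and $x^{j+1}:=x^j+h\mathbf 1+ke_{j+1}$. Then $|T(0,x^1)|=1$ and $x^d=n\mathbf 1$. By $d-1$ applications of the proposition, $\mathrm P\{Z_n=0\}\le(d-1)\epsilon$. ∎

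## 3. Liapounov Exponents

By (2.1), the function $z\mapsto p\,\mathrm E|T(0,z)|^s$ is supermultiplicative on $\mathbf Z^d_+$. Fekete's lemma shows that $\gamma(s)$ exists. Since the $d$ cyclic permutations of $z$ add up to $|z|\mathbf 1$, we also get
$$p\,\mathrm E|T(0,z)|^s\le e^{\gamma(s)|z|}\qquad(z\in\mathbf Z^d_+).\tag{3.1}$$
The function $\gamma(s)/s$ is nondecreasing, with values in $[0,\log d]$.

### 3.1. A replica estimate

The next lemma is where recurrence enters. As in Foondun and Khoshnevisan [FK], we detect exponential growth of a replica moment by expanding its Laplace transform in a geometric series governed by the replica resolvent.

**Lemma 3.1.** *If $s>1$, then $\gamma(s)/s>\log(dm)$. If $s>2$, then $\gamma(s)/s>\gamma(2)/2$.*

*Proof.* Let $\nu\in\{1,2\}$ and $s>\nu$. We first construct a number $\lambda$ and a law $\mathbf P$ on $\nu$-tuples of infinite paths from $0$ such that
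$$\mathrm E[T(0,z)^\nu]=e^{\lambda|z|}\,\mathbf P\{\text{all $\nu$ paths visit }z\}.\tag{3.2}$$
For $\nu=1$, take $\lambda:=\log(dm)$ and the walk with uniform steps.

For $\nu=2$, consider *excursions*: pairs of paths from $0$, of equal length $k\geq1$, which meet at their two ends and nowhere else. Give each the weight $m^{2(k-1)}e^{-\lambda k}$. The difference of two uniform walks is recurrent, since $d-1\le2$. The total weight therefore equals $m^{-2}>1$ when $\lambda=2\log(dm)$. Choose the larger $\lambda$ for which it equals one. Concatenating independent excursions gives (3.2), whence $\gamma(2)\le\lambda$. The length of an excursion has exponential tails.

In both cases it suffices to prove that $\nu\gamma(s)/s>\lambda$.

Add an independent uniform walk $S$. Let $N_k$ count the levels $j<k$ at which $S$ meets exactly one of the $\nu$ paths. Define
$$\Psi_\nu(\epsilon,\beta):=\sum_{k\ge0}e^{-\beta k}\,\mathbf E\big[(1+\epsilon)^{N_k};\ \text{all $\nu+1$ paths meet on }H_k\big],$$
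and $U_\nu(\beta):=\Psi_\nu(0,\beta)$.

Let $R_0=0,R_1,\dots$ be the successive sites common to the $\nu$ paths. Then $R_n-S_{|R_n|}$ is an aperiodic random walk on $H_0$ with finite variance. It has mean zero by permutation symmetry. Also $\mathbf P\{|R_n|>Cn\}\le e^{-n}$ for a suitable $C$. The local limit theorem gives, as $\beta\downarrow0$,
$$U_\nu(\beta)\asymp\Upsilon(\beta):=\sum_{n\ge1}e^{-\beta n}n^{-(d-1)/2}\to\infty.$$

Let $\tau$ be the first positive level on which all $\nu+1$ paths meet. Then $\Psi_\nu=\sum_{n\ge0}\phi_\epsilon^n$, where
$$\phi_\epsilon:=\mathbf E[(1+\epsilon)^{N_\tau}e^{-\beta\tau}],\qquad\phi_0=1-1/U_\nu(\beta).$$
Since $\mathbf P\{\tau\le2,\,N_\tau\ge1\}>0$, we have $\phi_\epsilon\ge\phi_0+c\epsilon$ for $\beta\le1$. If $\nu=1$, then $\phi_\epsilon=(1+\epsilon)\phi_0$. Take $\epsilon:=\Upsilon(\beta)^{-2/3}$. It follows that, for any fixed $c_1,c_2>0$ and all small $\beta$,
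$$\Psi_\nu(c_1\epsilon,\beta)=\infty\qquad\text{and}\qquad\Psi_1(c_2\epsilon^2,\beta)<\infty.\tag{3.3}$$

We test $T^\nu$ against
$$\Phi(z):=d^{-|z|}\sum_{\pi:\,0\to z}\ \prod_{y\in\pi\setminus\{z\}}\big(1+\epsilon(\eta_y-m)\big).$$
Taking expectations site by site gives, with $c_1:=(1-m^2)/m$,
$$\sum_ze^{-(\lambda+\beta)|z|}\,\mathrm E[T(0,z)^\nu\Phi(z)]=\Psi_\nu(c_1\epsilon,\beta)=\infty.\tag{3.4}$$

Define $q$ by $\nu/s+1/q=1$. By hypercontractivity [OD, Chapter 10], there is $c_2=c_2(p,q)$ such that
$$\Big\|\sum_Aa_A\prod_{y\in A}(\eta_y-m)\Big\|_q^2\le\sum_Ac_2^{\#A}a_A^2$$
for all coefficients $a_A$. Hence $\sum_ze^{-\beta|z|}\|\Phi(z)\|_q^2\le\Psi_1(c_2\epsilon^2,\beta)<\infty$.

By Hölder's inequality and (3.1), the terms of (3.4) are at most $C\exp\{(\nu\gamma(s)/s-\lambda-\beta/2)|z|\}$. Therefore $\nu\gamma(s)/s\ge\lambda+\beta/2$. ∎

### 3.2. Proof of Proposition 1.5

We play the tail of a maximal path sum against a finite-volume criterion. Junk and Lacoin [JL1, JL2] developed arguments of this type for positive weights.

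Suppose, to the contrary, that $\gamma(s)=sg$ for some $s>0$. Let $\alpha$ be the supremum of all such $s$. Lemma 3.1 implies that $\alpha\le2$. Put
$$t(z):=e^{-g|z|}|T(0,z)|,\qquad t^*:=\sup_zt(z).$$
By (3.1) and continuity, $p\,\mathrm E\,t(z)^\alpha\le1$.

*Step 1.* We claim that
$$\mathrm P\{t^*>A\}\le p^{-1}A^{-\alpha}\qquad(A>0).\tag{3.5}$$
We may assume that $A>1$. Let $\pi_\ell$ be the probability that $t(z)>A$ for some $z$ with $|z|\le\ell$. Restart at a lowest site where $t>A$, then at a lowest site where $t>A^2$, and so on, using (2.1) each time. This yields
$$(p\pi_\ell)^j\le\mathrm P\Big\{\max_{|z|\le j\ell}t(z)>A^j\Big\}\le p^{-1}(j\ell+1)^dA^{-j\alpha}.$$
Take $j$th roots, and let $j\to\infty$ and then $\ell\to\infty$, to obtain (3.5).

*Step 2.* Fix $s'>\alpha$ with $d(1-\alpha/s')<1/4$. There exist $z_0\neq0$ and $B>1$ such that
$$p\,\mathrm P\{t(z_0)\ge B\}\ge B^{-s'}.$$
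Otherwise, integrating the tail up to $d^{|z|}$ would give $\mathrm E\,t(z)^{s'}=O(|z|)$, contrary to $\gamma(s')>s'g$.

Fix $j\ge1$ and $\lambda>0$. Tile $\mathbf Z^d$ periodically by cubes of side $\ell:=j|z_0|+1$, and order the cubes lexicographically. If $y$ is the lowest corner of a cube, then $t(y)$ is determined by the earlier cubes. The value $t(y+jz_0)$ is determined by these together with the cube itself. By $j$ applications of (2.1),
$$\mathrm P\{t(y+jz_0)\ge B^jt(y)\mid\text{earlier cubes}\}\ge B^{-js'}.$$

Consider the corners $y\ge0$ with $|y|\le k$, and call one a success if $t(y+jz_0)>\lambda B^j$. Decomposing according to the first success gives
$$B^{-js'}\sum_y\mathrm P\{t(y)>\lambda,\ \text{no success before }y\}\le\mathrm P\{t^*>\lambda B^j\}.$$
There are no successes when $t^*\le\lambda B^j$. Summing over the $\ell^d$ translates of the tiling, we find that
$$\sum_{|y|\le k}\mathrm P\{t(y)>\lambda\}\le\big(\ell^dB^{js'}+(k+1)^d\big)\,\mathrm P\{t^*>\lambda B^j\}.$$
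Take the least $j\geq1$ with $B^{js'}\ge k^d$. By (3.5), the right-hand side is at most $Ck^{1/4}\lambda^{-\alpha}$. The left-hand side is also at most $(k+1)^d$.

Integrate against $s\lambda^{s-1}\,d\lambda$. For $s<\alpha$ close enough to $\alpha$, the numbers $a_k:=\sum_{y\in H_k}\mathrm E\,t(y)^s$ then satisfy
$$a_0+\dots+a_k=O(k^{1/2}).\tag{3.6}$$

*Step 3.* Let $b_k$ be the least constant such that, for all $u$ on $H_0$,
$$e^{-sgk}\,\mathrm E\sum_{y\in H_k}|uT(y)|^s\le b_k\sum_x|u(x)|^s.$$
If $b_k<1$ for some $k\ge1$, then iteration gives $\gamma(s)<sg$, which is impossible.

If $\alpha\le1$, then $s<1$ and $b_k\le a_k$. So (3.6) supplies such a $k$.

If $\alpha>1$, we take $s\in(1,\alpha)$. Lemma 3.1 gives $dm\,e^{-g}<1$. Let $u_j$ be the restriction of $\mathrm E[uT]$ to $H_j$, so that $\|u_j\|_s\le(dm)^j\|u\|_s$. For $y\in H_k$, telescoping along each path shows that
$$uT(y)=u_k(y)+\sum_{j<k}\sum_{z\in H_j}u_j(z)\,(\eta_z-m)\,\eta_zT(z,y).$$
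The summands are martingale differences when they are ordered by decreasing level. For $1\le s\le2$, martingale differences satisfy $\mathrm E|\sum X_i|^s\le2\sum\mathrm E|X_i|^s$ [vBE]. Hence
$$b_k\le C\sum_{j=0}^k(dm\,e^{-g})^{js}a_{k-j}.$$
By (3.6), $b_1+\dots+b_k=O(k^{1/2})$, and again some $b_k<1$. ∎

## 4. Localization

### 4.1. A growth estimate

Define
$$G_n:=\mathrm E\log\max_{z\in H_{dn}}\big(|T(0,z)|^\theta e^{-4\|z\|}\big),\qquad G:=\limsup_{n\to\infty}\frac{G_n}n .$$
Straight paths show that $G>-\infty$. By Jensen's inequality, $G_n\le(\theta/s)\log\sum_{z\in H_{dn}}\mathrm E|T(0,z)|^s$ for every $s>0$. Thus (3.1) gives $G\le d\theta g$, and Proposition 1.5 gives
$$\chi:=d\gamma(\theta)-G>0.$$
Note also that $d\gamma(\theta)\le d\theta\log d<1$.

Let $u$ and $v$ be nonzero, finitely supported functions, each on some level. Put
$$w(x):=\max_y|v(y)|^\theta e^{-4\|x-y\|},\qquad S(u):=\sum_x|u(x)|^\theta w(x).$$
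Then $\log w$ is $4$-Lipschitz for $\|\cdot\|$, and $w(x+\mathbf 1)=w(x)$. We call $u$ *$K$-tame* if there exist $x$ and $y$ such that
$$\|x-y\|\le K\qquad\text{and}\qquad|u(x)v(y)|^\theta\ge S(u)/K.$$
The next lemma says that a function which is not tame grows faster than the long-run rate $G$.

**Lemma 4.1.** *For every $\epsilon>0$ there exist $L$ and $K$, independent of $u$ and $v$, with the following property. If $u$ is a function on $H_k$ and $u'$ is the restriction of $uT$ to $H_{k+dL}$, then*
$$\frac1L\,\mathrm E\log\frac{S(u')}{S(u)}\ge G-\epsilon+\frac\chi2\,\mathbb 1\{u\text{ is not $K$-tame}\}.$$

*Proof.* For $x$ in the support of $u$, define
$$\kappa(x):=\frac{|u(x)|^\theta w(x)}{S(u)},\qquad\xi_x:=\max_z\frac{|u'(z)|^\theta w(z)}{|u(x)|^\theta w(x)\,(1+\|z-x\|)^d}.$$
Levels have dimension $d-1$, so $\sum_x\kappa(x)\xi_x\le C\,S(u')/S(u)$. By concavity,
$$\log\frac{S(u')}{S(u)}\ge\sum_x\kappa(x)\log\xi_x-C.\tag{4.1}$$
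Follow a particle from $x$ for $dL$ steps, using Lemma 2.1 at each step with the least $l$ that works. These values of $l$ have geometric tails. Therefore
$$\|(\log\xi_x)^-\|_2\le CL,\qquad\Big\|\Big(\log\frac{S(u')}{S(u)}\Big)^-\Big\|_2\le CL,\tag{4.2}$$
where $C$ depends only on $p$.

Take $h$ from Proposition 2.3, with offset zero and a small error probability $\epsilon'$. For $L\ge4h$, put
$$X_x:=\log\max_{z\in H_{k+dL}}\frac{|T(x+h\mathbf 1,z)|^\theta w(z)}{w(x)}.$$
Then $|X_x|\le CL$ and $\mathrm EX_x\ge G_{L-h}$. The maximizing site depends only on the signs above $H_{k+dh}$. So Proposition 2.3 gives $\log\xi_x\ge X_x-C_{\epsilon'}\log L$ with probability at least $1-\epsilon'$. By (4.2),
$$\mathrm E\log\xi_x\ge\mathrm EX_x-C\sqrt{\epsilon'}L-C_{\epsilon'}\log L.$$
We fix $\epsilon'$ small, and then $L$ large along a suitable subsequence, so that
$$\mathrm E\log\xi_x\ge\mathrm EX_x-\tfrac\epsilon2L,\qquad G_{L-h}\ge(G-\tfrac\epsilon2)L,\qquad\tfrac p4\,\mathrm E|Z_L|^\theta\ge e^{(G+\chi-\epsilon/2)L}.\tag{4.3}$$
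Together with (4.1), this proves the lower bound $G-\epsilon$ for every $u$.

Now suppose that $u$ is not $K$-tame. Call $x$ *far* if the maximum defining $w(x)$ is attained at some $y$ with $\|x-y\|>K$. Call it *near* otherwise. Every near site has $\kappa(x)<1/K$. There are two cases.

*The far sites have $\kappa$-mass at least $1/2$.* Let $x$ be far, with maximizer $y$. The derivative of $\|\cdot-y\|$ at $x$ is at most $-1/\sqrt6$ in one of the directions $e_i$. If $K$ is large compared with $L$, then $z:=x+h\mathbf 1+d(L-h)e_i$ satisfies $\|z-y\|\le\|x-y\|-L/2$. Since $|T(x+h\mathbf 1,z)|=1$, we get
$$X_x\ge2L\ge(G+\chi)L.$$
The assertion follows from (4.1) and (4.3).

*The near sites have $\kappa$-mass at least $1/2$.* We have
$$\frac{S(u')}{S(u)}\ge\sum_{x\text{ near}}\kappa(x)\zeta_x,\qquad\zeta_x:=\min\Big\{\frac{|u'(x+L\mathbf 1)|}{|u(x)|},\ d^{dL}\Big\}^\theta .$$
By (2.1), $\mathrm E\zeta_x\ge p\,\mathrm E|Z_L|^\theta$. The variables $\zeta_x$ and $\zeta_{x'}$ are independent when $\|x-x'\|>2dL$, so the sum has variance at most $C_L/K$. It therefore exceeds $\frac p4\mathrm E|Z_L|^\theta$ with probability tending to one as $K\to\infty$, uniformly in $u$ and $v$. The assertion follows from (4.2) and (4.3). ∎

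### 4.2. Proof of Theorem 1.6

Let $\epsilon,L,K$ be as in Lemma 4.1. Let $u_n$ be the restriction of $T(0,\cdot)$ to $H_{dn}$. It is never identically zero, because of straight paths.

Fix $v$, and put $s_n:=\mathrm E\log S(u_n)$. Since $w(x)\le C_ve^{-4\|x\|}$, we have $s_n\le G_n+O(\log n)$. Thus
$$\sum_{n<N}(s_{n+L}-s_n)\le LNG+o(N).$$
Lemma 4.1 now implies that
$$\limsup_{N\to\infty}\frac1N\sum_{n<N}\mathrm P\{u_n\text{ is not $K$-tame}\}\le\frac{2\epsilon}\chi.\tag{4.4}$$

Take $h$ and $c$ from Proposition 2.3 for this $\epsilon$ and $K$. Let $u:=u_{n-b-h}$, and let $v(y):=|T(y,n\mathbf 1)|$ on $H_{d(n-b)}$. The function $v$ is independent of $u$. Up to a diagonal translation, its law does not depend on $n$ and has finite support. So (4.4) applies to the pair $(u,v)$.

If $u$ is $K$-tame, then Proposition 2.3 gives $|Z_n|^\theta\ge c^\theta S(u)/K>0$ with conditional probability at least $1-\epsilon$. On the other hand, we always have
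$$\sum_{y\in H_{d(n-b)}}|\mu(y)|^\theta\le\sum_{x,y}|u(x)T(x,y)v(y)|^\theta\le C_hS(u).$$
None of $c$, $K$, and $C_h$ depends on $b$, and $\epsilon$ is arbitrary. ∎

## 5. Reversing the Sign

We shall pick a level at random and reverse the signs near the sites that carry $Z:=Z_n$. This reverses the sign of $Z$. The task is to show that it hardly changes the law of $\eta$.

### 5.1. The transformation

Suppose that every level is partitioned into finite sets, called *blocks*. Fix $\tau,\delta\in(0,1)$. Write $\mu(I):=\sum_{x\in I}\mu(x)$, and let $\eta^F$ denote $\eta$ with its signs reversed on $F$.

For an interior level $H$, let $F_H$ be the union of the blocks $I\subset H$ such that
$$|\mu(I)|>\tau\max_{I'\subset H}|\mu(I')|.$$
Call $H$ *active* if $F_H\ne\varnothing$ and every block of $F_H$ contains a site $x$ with $|\mu(x)|\ge\delta\sum_{x'\in H}|\mu(x')|$. In that case $F_H$ has at most $1/\delta$ blocks. Define
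$$\rho_H:=\mathbb 1\{H\text{ is active}\}\prod_{x\in F_H}\Big(\frac p{1-p}\Big)^{\eta_x}.$$

Reversing whole blocks of $H$ changes neither $F_H$ nor whether $H$ is active. We may therefore sum over the possible values of $F_H$ and change variables. For bounded $\varphi$, this gives
$$\mathrm E[\rho_H\,\varphi(\eta)]=\mathrm E[\varphi(\eta^{F_H});\ H\text{ is active}].\tag{5.1}$$
For two distinct levels, the same change of variables gives
$$\mathrm E[\rho_H\rho_{H'}]=\mathrm E\,\mathcal N.\tag{5.2}$$
Here $\mathcal N$ is the number of pairs $(F,F')$ such that:

- in $\eta^{F'}$, the level $H$ is active and $F_H=F$;
- in $\eta^{F}$, the level $H'$ is active and $F_{H'}=F'$.

Either member of such a pair determines the other.

We shall write
$$Z=\sum_{x\in H,\ y\in H'}a(x,y)\,\eta_x\eta_y,\tag{5.3}$$
where the finitely supported matrix $a$ does not depend on the signs on $H\cup H'$.

### 5.2. Two estimates for $\mathcal N$

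The first estimate is uniform in the sizes of the blocks.

**Lemma 5.1.** $\mathrm E(\mathcal N^2)\le C(p,\delta)$.

*Proof.* Condition on $a$, and let $\xi$ and $\zeta$ be the signs on $H$ and $H'$. Say that a nonempty union of blocks *fits* a vector $f\neq0$ if each of its blocks contains a site $x$ with $|f(x)|\ge\delta\|f\|_1$. In a counted pair, $F$ fits $a\zeta^{F'}$ and $F'$ fits $a^{\mathsf T}\xi^F$. By symmetry, it suffices to count the pairs with $\|a^{\mathsf T}\xi^F\|_1\le\|a\zeta^{F'}\|_1$.

Condition on $\zeta$ as well. List the distinct sets $F_k$ that fit $a\zeta^{F'}$ for some union $F'$ of at most $1/\delta$ blocks. For each $k$, choose such an $F'=F_k'$ for which $f_k:=a\zeta^{F'_k}$ has the largest norm $s_k:=\|f_k\|_1$. Order the list so that $s_1\ge s_2\ge\cdots$. The number of pairs in question is at most $\sum_k\mathbb 1_{E_k}$, where
$$E_k:=\{\|a^{\mathsf T}\xi^{F_k}\|_1\le s_k\}.$$
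By Minkowski's inequality, it is enough to prove that
$$\mathrm P(E_k)\le C\exp(-ck^{\delta/2}),\tag{5.4}$$
with constants that depend only on $p$ and $\delta$.

The sets $F_l\cup F_l'$, $l\le k$, are distinct, and each has at most $2/\delta$ blocks. By the sunflower lemma [ER], at least $ck^{\delta/2}$ of them consist of a common core and pairwise disjoint petals. Since the $F_l$ are distinct, at most one petal misses $H$. Discard it, and let $\Lambda$ be the remaining set of indices. For $l\in\Lambda$, choose $x_l\in H$ in the $l$th petal with
$$|f_l(x_l)|\ge\delta\|f_l\|_1\ge\delta s_k.$$

Next we thin $\Lambda$, as in Rosenthal's disjointification lemma [Ros]. Keep each index independently with probability $\delta/4$. By Markov's inequality, a kept index $l$ satisfies
$$\sum_{l'\text{ kept},\ l'\ne l}|f_l(x_{l'})|\le\tfrac12|f_l(x_l)|\tag{5.5}$$
with probability at least $1/2$. Hence there is $\Lambda'\subset\Lambda$, with $\#\Lambda'\ge\delta\,\#\Lambda/8$, within which (5.5) holds for every index.

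Put $\xi':=\xi^{F_k}$. Let $\zeta^0$ be $\zeta$ with its signs reversed on the core, and let $b:=\langle a^{\mathsf T}\xi',\zeta^0\rangle$. The vectors $\zeta^{F_l'}-\zeta^0$ have disjoint supports. So on $E_k$,
$$|b|\le s_k,\qquad\sum_{l\in\Lambda'}|\langle\xi',f_l\rangle-b|\le2s_k.$$
Round $b$ toward zero to a multiple $b'$ of $\delta s_k/8$. There are at most $17/\delta$ possibilities for $b'$. On $E_k$, all but at most $16/\delta$ indices $l\in\Lambda'$ satisfy
$$|\langle\xi',f_l\rangle-b'|\le\tfrac14|f_l(x_l)|.\tag{5.6}$$

Fix $b'$, and condition on the signs off $\{x_l:l\in\Lambda'\}$. By (5.5), inequality (5.6) implies that
$$|\xi'_{x_l}f_l(x_l)+c_l|\le\tfrac34|f_l(x_l)|$$
for a number $c_l$ that is now fixed. At most one value of $\xi'_{x_l}$ satisfies this. These last conditions therefore fail independently, each with probability at least $p$. The binomial tail bound proves (5.4). ∎

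The second estimate is deterministic. Define the matrix of block sums
$$\Gamma(I,J):=\sum_{x\in I,\,y\in J}a(x,y)\eta_x\eta_y .$$

**Lemma 5.2.** *There is an absolute constant $C_0$ with the following property. Suppose that $\Gamma$ is within $\epsilon$, in the entrywise $\ell^1$ norm, of a sum of matrices $\Gamma_c$ that have disjoint sets of rows and disjoint sets of columns. Let $z_c$ be the modulus of the sum of the entries of $\Gamma_c$, and let $z_*:=\max_cz_c$. Assume that:*

1. *for all $c$ and all sign vectors $\sigma,\sigma'$, each of $\Gamma_c\sigma$ and $\Gamma_c^{\mathsf T}\sigma'$ is within $2\epsilon$ in $\ell^1$ of a vector with at most one nonzero entry;*
2. *$\tau z_*>C_0\epsilon$, and $|z_c-\tau z_*|>C_0\epsilon$ for all $c$.*

*Then $\mathcal N\le1$.*

*Proof.* We write $\approx$ for equality up to an absolute multiple of $\epsilon$. In this proof, $\mathbf 1$ is the all-ones vector indexed by blocks. By (1),
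$$\|\Gamma_c\sigma\|_1\approx|\langle\sigma',\Gamma_c\sigma\rangle|\approx\|\Gamma_c^{\mathsf T}\sigma'\|_1$$
for all $\sigma$ and $\sigma'$. Thus all of these quantities are $\approx z_c$.

Call $c$ *heavy* if $z_c>\tau z_*$. By (2), in any counted pair, $F$ consists of exactly one row of each heavy $\Gamma_c$, and $F'$ of exactly one column. We prove that the row does not depend on the pair.

Fix a heavy $c$, and write $z:=z_c$. We may assume that the entries of $\Gamma_c$ add up to $z$. Then $\Gamma_c\mathbf 1\approx ze_{I_0}$ and $\Gamma_c^{\mathsf T}\mathbf 1\approx ze_{J_0}$ for some $I_0$ and $J_0$. For each column $J$, there is a row $I(J)$ such that
$$\Gamma_c(\mathbf 1-2e_J)\approx\pm z\,e_{I(J)}.$$
Adding the entries shows that the sign is minus exactly when $J=J_0$. Therefore
$$2\Gamma_ce_{J_0}\approx z(e_{I_0}+e_{I(J_0)}),\qquad2\Gamma_ce_J\approx z(e_{I_0}-e_{I(J)})\quad(J\ne J_0).$$

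Let $J$ be the column in $F'$, so that $I(J)$ is the row in $F$. Suppose that $J\ne J_0$. The $J$th entry of some $\Gamma_c^{\mathsf T}\sigma'$ has modulus $\approx z$, so $\|\Gamma_ce_J\|_1\ge z-O(\epsilon)$. Hence $I(J)\ne I_0$. Now
$$\Gamma_c(\mathbf 1-2e_{J_0}-2e_J)\approx z\,(e_{I(J)}-e_{I_0}-e_{I(J_0)}).$$
The left-hand side has norm $\approx z$. The right-hand side has norm $3z$ unless $I(J)=I(J_0)$. So the row in $F$ is $I(J_0)$ in every case. This determines $F$, and hence $F'$. ∎

### 5.3. Proof of Theorem 1.2

In view of Corollary 2.4, it remains to prove (1.2).

Let $n$ be uniform on $\{B+1,\dots,N\}$ and independent of $\eta$. For $1\le b\le B$, write $\rho_b$, $\mathcal N_{bb'}$, and $\mathcal G_b$ for the objects attached to the levels $H_{d(n-b)}$. By Theorem 1.6, for each $\epsilon>0$ there is $K(\epsilon)\geq1$, independent of $B$, such that
$$\max_{b\le B}\mathrm P\big(\mathcal G_b(K(\epsilon))^c\big)\le\epsilon\qquad\text{for all large }N.$$
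We use this for three values of $\epsilon$. We then choose $B$, and take $N$ large last. Our goal is to make $\mathrm E|\Delta_n|$ small.

*Step 1: The transformation reverses the sign.* Fix $\epsilon>0$, and let $K:=K(\epsilon)$. Choose $\tau_0>0$ with $K^4(2\tau_0)^{3/4}<1/2$. Let $\tau$ be uniform on $[\tau_0,2\tau_0]$, independently of everything else. Put
$$\delta:=K^{-4}(\tau_0K^{-7/3})^{4/3}.$$

Work on $\mathcal G_b(K)$, in units where $|Z|=1$. Whatever the blocks are,
$$\sum_I|\mu(I)|^{1/4}\le K,\qquad K^{-4/3}\le\max_I|\mu(I)|\le\sum_x|\mu(x)|\le K^4.$$
A block $I$ of $F_H$ satisfies $\tau_0K^{-4/3}\le|\mu(I)|\le K\max_{x\in I}|\mu(x)|^{3/4}$. So the level is active.

The remaining blocks satisfy $\sum|\mu(I)|\le K(\tau K^4)^{3/4}<1/2$. So $Z(\eta^{F_H})=-Z+2\mu(H\setminus F_H)$ has the sign opposite to that of $Z$. By (5.1),
$$\mathrm E\rho_b\ge1-\epsilon,\qquad\big|\mathrm E[\rho_b\operatorname{sgn}Z\mid n]+\Delta_n\big|\le2\,\mathrm P(\mathcal G_b(K)^c\mid n).\tag{5.7}$$

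*Step 2: Localization on two levels.* Let $\epsilon_1>0$ be small; it will be fixed in terms of $\epsilon$, $p$, and $\delta$. Put $K_1:=K(\epsilon_1)$ and $K_2:=2K_1^2/p$. For $b\ne b'$, let $H,H'$ be the corresponding levels, and let $a$ be as in (5.3). Define
$$R(x):=\max_y|a(x,y)|,\qquad R'(y):=\max_x|a(x,y)|,\qquad V:=\sum_{y\in H'}|\mu(y)|.$$
Let $\mathcal F$ be generated by $n$ and the signs off $H'$. Then $a$ and $V$ are $\mathcal F$-measurable, and $|Z|\le V$.

As in (2.1), $\mathrm P\{|\mu(x)|\ge R(x)\mid\mathcal F\}\ge p$ for every $x\in H$. Hence
$$\mathrm P\Big\{\sum_{x\in H}|\mu(x)|^\theta\ge\frac p2\sum_xR(x)^\theta\ \Big|\ \mathcal F\Big\}\ge\frac p2.$$
If $\sum R^\theta>(2K_1/p)V^\theta$, it follows that $\mathcal G_b(K_1)$ fails with conditional probability at least $p/2$. So this inequality has probability at most $2\epsilon_1/p$. Also, $V^\theta\le K_1|Z|^\theta$ on $\mathcal G_{b'}(K_1)$. By symmetry, the event
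$$\mathcal E:=\mathcal G_b(K_1)\cap\mathcal G_{b'}(K_1)\cap\Big\{\sum R^\theta\le K_2|Z|^\theta,\ \ \sum R'^\theta\le K_2|Z|^\theta\Big\}$$
satisfies $\mathrm P(\mathcal E^c)\le6\epsilon_1/p$.

On $\mathcal E$, for any $t>0$, the sets $A:=\{R\ge t|Z|\}$ and $A':=\{R'\ge t|Z|\}$ have at most $K_2t^{-1/4}$ points each. Since $|a(x,y)|\le\sqrt{R(x)R'(y)}$,
$$\sum_{x,y}|a(x,y)|^{1/2}\le K_2^2|Z|^{1/2},\qquad\sum_{(x,y)\notin A\times A'}|a(x,y)|\le2K_2^3t^{1/4}|Z|.\tag{5.8}$$
Let $\epsilon_2\in(0,1/2)$ be small; it will be fixed in terms of $\epsilon_1$, $K_2$, and $\tau_0$. Choose $t$ so that the last bound equals $\epsilon_2|Z|$. Let $M$ be the resulting bound on $\#A$ and $\#A'$.

*Step 3: A gap in the distances.* We define scales recursively, starting from $r_1:=1$. Given $r_k$, choose integers
$$\ell_k\ge2M^2r_k/\epsilon_1,\qquad L_k\ge\epsilon^{-1}p^{-2\ell_k^d/\delta},\qquad r_{k+1}>2M(2\ell_k+dL_k).$$
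Put $\kappa:=\epsilon_2/(2MK_1^4)$, and consider two events:

- $\mathcal B^k_{bb'}$: for some sign vector $\sigma$ on $H'$, we have $|a\sigma|\ge\epsilon_2|Z|/M$ at two sites of $H$ whose distance lies in $[r_k,r_{k+1})$;
- $\mathcal C^k_b$: we have $|\mu|\ge\kappa|Z|$ at two sites of $H$ whose distance lies in $[r_k,r_{k+1})$.

On $\mathcal E\cap\mathcal B^k_{bb'}$, two statements hold. First, some $\sigma$ has $|a\sigma|\ge2\kappa V$ at two sites at such a distance. Second, by (5.8), the matrix $a$ has $\ell^1$ mass at most $\kappa V/2$ outside some set of $M'$ columns, where $M'$ depends only on $K_2$ and $\kappa$.

Both statements are $\mathcal F$-measurable. When they hold, $\eta$ agrees with $\sigma$ on those columns with conditional probability at least $p^{M'}$, and then $\mathcal C_b^k$ occurs. Thus
$$\mathrm P(\mathcal E\cap\mathcal B^k_{bb'})\le p^{-M'}\,\mathrm P(\mathcal C^k_b).\tag{5.9}$$

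Let $K_3:=K(\epsilon_1p^{M'})$. On $\mathcal G_b(K_3)$, at most $K_3\kappa^{-1/4}$ sites of $H$ have $|\mu|\ge\kappa|Z|$. So $\mathcal C^k_b$ occurs for at most $K_3^2\kappa^{-1/2}$ values of $k$. Choose
$$k_0\ge\frac{K_3^2\kappa^{-1/2}}{\epsilon_1p^{M'}},\qquad B:=L_1L_2\cdots L_{k_0}.$$
The average of $\mathrm P(\mathcal C^k_b)$ over $k\le k_0$ and $b\le B$ is at most $2\epsilon_1p^{M'}$. The same bound then holds for the average over $b\in W$, for some $k\le k_0$ and some set $W$ of $L:=L_k$ consecutive values of $b$. By (5.9),
$$\frac1{L^2}\sum_{b\ne b'\in W}\mathrm P\big(\mathcal E\cap(\mathcal B^k_{bb'}\cup\mathcal B^k_{b'b})\big)\le4\epsilon_1.\tag{5.10}$$

*Step 4: The choice of blocks.* Tile $\mathbf Z^d$ by cubes of side $\ell_k$, with an independent uniform shift. The blocks are the intersections of the cubes with the levels. Then $\rho_b^2\le\epsilon L$.

Fix $b\ne b'$ in $W$. Suppose that $\mathcal E$ occurs and that neither $\mathcal B^k_{bb'}$ nor $\mathcal B^k_{b'b}$ does. Again use units where $|Z|=1$.

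Two sites of one level at distance less than $r_k$ fall in different blocks with probability at most $2r_k/\ell_k$. So with conditional probability at least $1-\epsilon_1$, no such pair in $A$, or in $A'$, is separated. We assume that this is the case.

Join blocks $I\subset H$ and $J\subset H'$ if $a(x,y)\ne0$ for some $x\in I\cap A$ and $y\in J\cap A'$. Restrict $a$ to $A\times A'$, and form the block sums as in the definition of $\Gamma$. The result is a sum of matrices $\Gamma_c$, indexed by the connected components, and it is within $\epsilon_2$ of $\Gamma$. A component has at most $2M$ blocks, and $a(x,y)\ne0$ implies $\|x-y\|\le dL$. So every component has diameter less than $r_{k+1}$.

We verify condition (1) of Lemma 5.2, with $\epsilon_2$ in place of $\epsilon$. Given block signs $\sigma_J$, put $\tilde\sigma(y):=\sigma_J\eta_y$ for $y\in J$. Consider the sites of $A$ in one component at which $|a\tilde\sigma|\ge\epsilon_2/M$. Their mutual distances are less than $r_{k+1}$, and hence less than $r_k$. They therefore lie in a single block. The entries of $\Gamma_c\sigma$ at all other blocks have total modulus at most $M(\epsilon_2/M)+\epsilon_2=2\epsilon_2$. The transpose is handled in the same way.

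For condition (2), note that $\sum_cz_c\ge1/2$, while $\sum_cz_c^{1/2}\le K_2^2$ by (5.8). Hence $z_*\ge1/(4K_2^4)$, and the number of $c$ with $z_c\ge\tau_0z_*/2$ is bounded in terms of $K_2$ and $\tau_0$. The numbers $z_c$ do not depend on $\tau$. So (2) fails with conditional probability at most $C(K_2,\tau_0)\epsilon_2$. We fix $\epsilon_2$ to make this at most $\epsilon_1$.

Lemma 5.2 and (5.10) now give
$$\frac1{L^2}\sum_{b\ne b'\in W}\mathrm P\{\mathcal N_{bb'}\ge2\}\le\Big(\frac6p+6\Big)\epsilon_1.\tag{5.11}$$

*Step 5: Conclusion.* Let $\bar\rho:=L^{-1}\sum_{b\in W}\rho_b$. The diagonal terms contribute at most $\epsilon$ to $\mathrm E(\bar\rho^2)$. For the others, we use (5.2), Lemma 5.1, (5.11), and the Cauchy–Schwarz inequality. This yields
$$\mathrm E(\bar\rho^2)\le\epsilon+1+\sqrt{C(p,\delta)(6/p+6)\epsilon_1}.$$
Since $\delta$ was chosen before $\epsilon_1$, we can fix $\epsilon_1$ so that the right-hand side is at most $1+2\epsilon$. By (5.7), $\mathrm E(\bar\rho-1)^2\le4\epsilon$. Finally,
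$$\big|\mathrm E[\bar\rho\operatorname{sgn}Z\mid n]-\Delta_n\big|\le\mathrm E\big[\,|\bar\rho-1|\ \big|\ n\big].$$
Comparing this with (5.7), we obtain
$$\frac1{N-B}\sum_{B<n\le N}|\Delta_n|\le\sqrt\epsilon+\epsilon$$
for all large $N$. Since $B$ does not depend on $N$ and $\epsilon$ is arbitrary, (1.2) follows. ∎
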